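# The Bernstein–von Mises theorem for Dirichlet process mixtures of Gaussians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a nonparametric Bernstein–von Mises (BvM) theorem for the Dirichlet process location mixture of Gaussians with a prior on the bandwidth. Uniformly over Hölder classes, the uncorrected posterior agrees with the Bayesian bootstrap up to $o(n^{-1/2})$. We find the sharp smoothness threshold for the functionals, which is the Donsker threshold $d/2$ in every dimension $d\ge2$. For $d\le3$ the true distribution needs no smoothness.

## 1. Introduction and results

Let $\phi_w$ be the $N(0,w^2I_d)$ density. We study the prior
$$p=p_{F,\sigma}=\phi_\sigma*F,\qquad F\sim \mathrm{DP}(\alpha),\qquad \sigma^{-\kappa}\sim\text{a gamma law},$$
with $F$ and $\sigma$ independent. Here $\alpha$ is a positive multiple of a nondegenerate Gaussian law and $0<\kappa\le2$. The case $\kappa=2$ is the usual conjugate prior. Put $d_*=\max(d,\kappa)$. We also consider the *capped prior*, obtained by conditioning on $\sigma\le s_n:=\exp\{-(\log\log n)^2\}$.

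The data $X=(X_1,\dots,X_n)$ are i.i.d. from $P_0$, with empirical measure $\mathbb P_n$. We write $P$ for the law with density $p$, and $Pg=\int g\,dP$. The question is whether posterior credible intervals for quantities such as $Pg$ are asymptotically valid confidence intervals.

### Previous results

Shen, Tokdar and Ghosal [STG] proved adaptive, nearly minimax contraction rates for Dirichlet mixtures of Gaussians. These rates are slower than $n^{-1/2}$ and say nothing about coverage.

BvM theorems are known for the unsmoothed Dirichlet process [Lo, RV], and for series, histogram and Gaussian process priors [RR, CR, CN, Ro]. Adaptive priors can violate them [RR, CR].

For mixtures, the closest results are the following.

- Franssen, Nguyen and van der Vaart [FNV] treat the finite-dimensional kernel parameter in frailty and errors-in-variables models.
- Yiu, Fong, Holmes and Rousseau [YFHR] treat $\int p^2$ for the prior of [STG] with $d=1$, after adding a one-step correction to every posterior draw. They call the BvM property of the posterior itself "a formidable open question for many popular families of priors, such as nonparametric mixtures".

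To our knowledge, no BvM theorem was known for the uncorrected posterior in the present model, in any dimension.

### New results

For $s>0$, let $C^s$ be the space of functions whose derivatives up to order $k=\lceil s\rceil-1$ are bounded, those of order $k$ being $(s-k)$-Hölder. Let $\langle x\rangle=(1+|x|^2)^{1/2}$, and let $C^s_m$ have the norm $\|\langle x\rangle^{-m}g\|_{C^s}$. Write $e_\xi(x)=e^{i\xi\cdot x}$. We use three conditions.

**(T)** $P_0e^{|x|^\tau}<\infty$ for some $\tau>0$.

**(R)** For every $a>0$ and all large $t$, $\ \sup_{|\xi|\ge t}|P_0e_\xi|/|\xi|\ge\exp(-t^a)$.

**(S$_\beta$)** $P_0$ has a bounded positive density $f_0$, and $\log f_0\in C^\beta_{m'}$ for some $m'$.

Condition (R) says that $P_0$ is not supersmooth. It holds if $|P_0e_{\xi_j}|\ge|\xi_j|^{-B}$ along a sequence with $|\xi_j|\uparrow\infty$ and $|\xi_{j+1}|\le|\xi_j|^B$. Uniform, beta, gamma and Laplace laws are examples.

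The Bayesian bootstrap is $\mathbb B_n=\sum_iW_i\delta_{X_i}$, where $W\sim\mathrm{Dir}(1,\dots,1)$ is independent of $X$.

**Theorem 1.** *Assume (T). If the prior is not capped, assume (R). If $d\ge4$, assume (S$_\beta$) for some $\beta>d/2-2$. Let $\mathcal G$ be the unit ball of $C^\gamma_m$, where $\gamma>d_*/2$ and $m\ge0$. Then a posterior draw $P$ can be coupled with $\mathbb B_n$ so that*
$$\sqrt n\,\sup_{g\in\mathcal G}|Pg-\mathbb B_ng|\to0\quad\text{in probability}.$$
*Consequently the posterior law of $\sqrt n(P-\mathbb P_n)$ converges weakly in $\ell^\infty(\mathcal G)$, in probability, to the $P_0$-Brownian bridge.*

**Theorem 2 (the threshold is sharp).** *Take either prior, $0<\gamma<d_*/2$ and any $\beta>0$. There are $P_0$ satisfying (T), (R) and (S$_\beta$), a function $g\in C^\gamma$ and $\delta>0$ such that, along a subsequence,*
$$\Pi\big(\sqrt n\,|Pg-P_0g|\le n^\delta\mid X\big)\to0\quad\text{in probability}.$$

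**Corollary.** *Let $P_0$ satisfy the assumptions of Theorem 1.*

*(a) If $g\in C^\gamma_m$, $\gamma>d_*/2$ and $\mathrm{Var}_{P_0}g>0$, then equal-tailed credible intervals for $Pg$ have asymptotically exact coverage. The posterior median is $\mathbb P_ng+o_P(n^{-1/2})$. This includes moments.*

*(b) If $d=1$ and $\kappa<2$, the distribution functions of $P$ and $\mathbb B_n$ are $o_P(n^{-1/2})$ apart in $L^1(\mathbb R)$. The 1-Wasserstein distance from $P$ to $P_0$ is $O_P(n^{-1/2})$.*

*(c) If (S$_\beta$) holds with $\beta>d_*/2$, the posterior law of*
$$\sqrt n\Big\{\int p^2-\int f_0^2-2(\mathbb P_n-P_0)f_0\Big\}$$
*converges in probability to $N(0,4\mathrm{Var}_{P_0}f_0)$.*

We do not treat matrix bandwidths, the endpoint $\gamma=d_*/2$, or the distribution function at a point. Supersmooth truths are covered only under the cap. We do not claim that the condition $\beta>d/2-2$ is necessary.

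### Method

The key idea of [STG], building on [R, KRV], is to correct a smooth function before convolving it with a Gaussian, which gives high-order approximation by positive mixtures. They apply this to the true density. We apply it, at every scale, to perturbations $p(1+th)$ of the posterior draw. Such perturbations remain in the model, so they cannot raise the likelihood much. This bounds $(P-\mathbb P_n)h$ without reference to $P_0$. Perturbing a likelihood maximiser to prove a Donsker theorem goes back to Nickl [N].

Conjugacy then gives the theorem for score functions, and the multiscale bound controls the difference between $g$ and a score. We also use the stick-breaking sieve of [STG].

## 2. Preliminaries

Put $\ell=\log n$. We write $a\lesssim b$ for $a\le Cb$, and $a\lessapprox b$ for $a\le\ell^Cb$ for all large $n$. Constants are nonrandom and may change from line to line. "Whp" means with probability tending to one, jointly over the data and the posterior draw. Set
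$$\Delta=\sqrt n(P-\mathbb P_n),\qquad \Delta^B=\sqrt n(\mathbb B_n-\mathbb P_n).$$
Let $B_t$ be the centred ball of radius $t$, and let $L=\ell^{2\max(1,1/\tau)}$. Then $P_0(B_{L/2}^c)\le n^{-3}$, so we may assume that all $X_i\in B_L$. We work with the uncapped prior and list the changes for the cap at the end of Section 4.

Let $K_wu=\phi_w*u$. Let $\mathcal M_w$ be the set of densities $\phi_w*Q$ with $Q$ a probability measure. Then $\mathcal M_w\subset\mathcal M_v$ for $v\le w$. The identity
$$\phi_w(x-y)\phi_w(x-z)=\phi_{\sqrt2w}(y-z)\,\phi_{w/\sqrt2}\big(x-\tfrac{y+z}2\big)$$
gives the following lemma.

**Lemma 1.** *If $p\in\mathcal M_w$ and $u\ge0$ is bounded, then $pK_wu$ is a multiple of an element of $\mathcal M_{w/\sqrt2}$. If $|u|\le1$, then $(K_wu)^2=K_{w/\sqrt2}u'$ with $|u'|\le1$.*

Fix a large integer $r$, exceeding the finitely many smoothness indices used below. We use the correction operator of [KRV, STG] in iterated form:
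$$T_w=\sum_{j<r}(I-K_w)^j,\qquad S_w=K_wT_w=I-(I-K_w)^r.$$
Then $\|T_wh\|_\infty\le2^r\|h\|_\infty$. The operator $S_w$ is convolution with a rescaled Schwartz kernel that reproduces polynomials of degree less than $2r$.

Write $\|h\|_{s,v}=\|h(v\,\cdot)\|_{C^s}$, which is increasing in $v$. For $s\le r$, $t>0$ and $w\le1$, Taylor's formula gives the usual kernel estimates
$$\begin{gathered}
\|h-S_wh\|_\infty\lesssim(w/v)^s\|h\|_{s,v},\qquad \|h-S_wh\|_{s,w}\lesssim w^s\|h\|_{C^s},\\
\|S_wh\|_{C^t}\lesssim(1+w^{s-t})\|h\|_{C^s}.
\end{gathered}\tag{1}$$

We quote two facts from [STG, Appendix B and Proposition 2]. The first extends a lemma of [GV1].

**(F1)** Let $Q$ be a probability measure on $B_L$, $w\le1$ and $\varepsilon<1/2$. There is a probability measure $Q'$ on $B_L$ with $\lesssim\{(L/w)\log(1/\varepsilon)\}^d$ atoms such that $\|\phi_w*(Q-Q')\|_\infty\lesssim\varepsilon w^{-d}$.

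**(F2)** In the stick-breaking representation $F=\sum_h\pi_h\delta_{z_h}$, the prior probability of $\sum_{h>H}\pi_h>\varepsilon$ is at most $\{e|\alpha|\log(1/\varepsilon)/H\}^H$, where $|\alpha|=\alpha(\mathbb R^d)$.

## 3. A multiscale inequality for posterior draws

Let $m_n(w)=\int\prod_ip_{F,w}(X_i)\,d\mathrm{DP}(F)$. Let $m_n$ be its average over the prior of the bandwidth.

**Lemma 2.** *Uniformly over data in $B_L$, $1/(4n)\le w\le1$ and $q\in\mathcal M_w$,*
$$m_n(w)\ge\exp(-\ell^Cw^{-d})\prod_iq(X_i).$$

*Proof.* Projecting the mixing measure of $q$ onto $B_L$ can only increase each $q(X_i)$, so assume it is carried by $B_L$. Mix it with the uniform law on $B_L$, giving the latter weight $1/n$. The resulting density satisfies $q'\ge\max\{(1-1/n)q,\ n^{-2}\}$ on $B_L$.

Apply (F1) to this mixing measure with $\varepsilon=n^{-d-6}$. In a grid of cubes of side $\varepsilon$, let $U_1,\dots,U_I$ be the cubes charged by $Q'$, so $I\lessapprox w^{-d}$. Let $U_0$ be the rest of $\mathbb R^d$. Every $\alpha(U_j)$ lies in $[e^{-\ell^C},|\alpha|]$.

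Write $F(U_j)=\Gamma_j/\sum_k\Gamma_k$ with independent $\Gamma_j\sim\mathrm{Gamma}(\alpha(U_j),1)$. Bounding the gamma density from below gives
$$\Pr\{0\le\Gamma_j-Q'(U_j)\le\varepsilon\}\ge c\,\alpha(U_j)\,\varepsilon^{1+|\alpha|}\ge e^{-\ell^C}.$$
If all these $I+1$ events occur, then on $B_L$
$$p_{F,w}\ge\frac{q'-C\varepsilon w^{-d-1}}{1+(I+1)\varepsilon}\ge(1-2/n)\,q.$$
Taking the product over $i$ proves the lemma. ∎

The prior probability of $\sigma\in[w/2,w]$ is at least $\exp(-Cw^{-\kappa})$, and the sets $\mathcal M_w$ are nested. Hence
$$m_n\ge\exp(-\ell^Cw^{-d_*})\prod_iq(X_i)\qquad\big(q\in\mathcal M_w,\ \tfrac1{2n}\le w\le1\big).\tag{2}$$
By Bayes' formula, the event $\prod_ip(X_i)<m_n/n$ has posterior probability at most $1/n$. So whp, simultaneously for all $w$ and $q$ as in (2),
$$\mathbb P_n\log(q/p)\le\ell^Cw^{-d_*}/n.\tag{3}$$

**Proposition 3.** *Whp, simultaneously for all $0<w\le\min(\sigma,1)$ and all bounded $u$,*
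$$|\Delta K_wu|\lessapprox w^{-d_*/2}\|u\|_\infty,\tag{4}$$
$$|\Delta K_wu|\lessapprox w^{-d_*/2}\|K_wu\|_{L^2(P)}+n^{-1/2}w^{-d_*}\|u\|_\infty.\tag{5}$$
*On the same event, if $w\le\sigma\le1$ and $d_*/2<s\le r$, then for all $h\in C^s$,*
$$|\Delta h|\lessapprox\sigma^{-d_*/2}\|h\|_{s,\sigma},\tag{6}$$
$$|\Delta h|\lessapprox w^{-d_*/2}\Big\{\|h\|_{L^2(P)}+n^{-1/2}w^{-d_*/2}\|h\|_\infty+(w/\sigma)^s\|h\|_{s,\sigma}\Big\}.\tag{7}$$

In particular, $u$ and $h$ may depend on the posterior draw.

*Proof.* Let $\|u\|_\infty\le1$ and $h=K_wu$. If $w^{-d_*}>n$, both (4) and (5) follow from $|\Delta h|\le2\sqrt n$. Otherwise $w\ge1/n$, and (5) implies (4).

For $|t|\le1/2$, Lemma 1 shows that $q=p(1+th)/(1+tPh)$ belongs to $\mathcal M_{w/\sqrt2}$. Insert it in (3), and use $y-y^2\le\log(1+y)\le y$ for $|y|\le1/2$. With $\delta^2=\ell^Cw^{-d_*}/n$ we obtain
$$t(\mathbb P_n-P)h\le\delta^2+t^2\mathbb P_nh^2.$$
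Choosing $|t|=\min\{1/2,\ \delta(\mathbb P_nh^2)^{-1/2}\}$ gives
$$|(\mathbb P_n-P)h|\le2\delta(\mathbb P_nh^2)^{1/2}+4\delta^2.$$
By Lemma 1 the same argument applies to $h^2$, at scale $w/\sqrt2$. Since $h^4\le h^2$, it yields $\mathbb P_nh^2\lesssim Ph^2+\delta^2$. This proves (5).

Now let $h\in C^s$ and $v\le\sigma$. By (1),
$$(S_{v/2}-S_v)h=S_{v/2}(I-S_v)h-S_v(I-S_{v/2})h=K_{v/2}u_v,$$
where $\|u_v\|_\infty\lesssim(v/\sigma)^s\|h\|_{s,\sigma}$. Sum (4) over $v=2^{-j}w$, $j\ge0$. Since $s>d_*/2$,
$$|\Delta(h-S_wh)|\lessapprox w^{-d_*/2}(w/\sigma)^s\|h\|_{s,\sigma}.$$
It remains to bound $\Delta S_wh=\Delta K_w(T_wh)$. Using (4) with $w=\sigma$ gives (6). Using (5) and (1) gives (7). ∎

## 4. Bandwidth, latent variables and contraction

**Lemma 4.** *For every fixed $A$, whp $n^{-2/\kappa}\le\sigma\le\ell^{-A}$.*

*Proof.* Taking $q=\phi_1$ in (2) gives $m_n\ge e^{-n\ell^C}$. The likelihood is at most $\sigma^{-nd}$, whose prior integral over $\{\sigma^{-\kappa}>n^2\}$ is at most $e^{-cn^2}$. This gives the lower bound.

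By (R) there are nonrandom $\xi_n$ with
$$\ell^{A+1}\le|\xi_n|\le2e^{\sqrt\ell},\qquad|P_0e_{\xi_n}|\ge\tfrac12e^{-\sqrt\ell}.$$
Suppose that $\sigma>\ell^{-A}$, and put $w=1/|\xi_n|$. Since $e_{\xi_n}=K_w(e^{1/2}e_{\xi_n})$, inequality (4) and Chebyshev's inequality give $|(P-P_0)e_{\xi_n}|\le n^{-1/2+o(1)}$ outside an event of vanishing probability. But $|Pe_{\xi_n}|\le e^{-\sigma^2|\xi_n|^2/2}\le e^{-\ell^2/2}$, a contradiction. ∎

Introduce the usual latent variables, $Z_i\mid F\sim F$ and $X_i\mid Z_i,\sigma\sim N(Z_i,\sigma^2I)$. Let $\theta_1,\dots,\theta_M$ be the distinct values of the $Z_i$. They partition the sample into clusters, of sizes $n_j$ and sample means $\bar X_j$. The joint posterior has the following standard conditional laws [GV2, Chapters 4–5].

**(C1)** Given $(X,F,\sigma)$, the $Z_i$ are independent with laws $F^{X_i}$, where $F^x(dz)=\phi_\sigma(x-z)F(dz)/p(x)$.

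**(C2)** Given $(X,Z,\sigma)$, we may write $F=VF'+(1-V)\sum_iW_i\delta_{Z_i}$. Here $V\sim\mathrm{Beta}(|\alpha|,n)$, $F'\sim\mathrm{DP}(\alpha)$ and $W\sim\mathrm{Dir}(1,\dots,1)$ are independent.

**(C3)** Given $X$, $\sigma$ and the partition, the $\theta_j$ are independent Gaussians, with $\mathrm{Cov}\,\theta_j\preceq(\sigma^2/n_j)I$ and $|E\theta_j-\bar X_j|\lesssim L\sigma^2/n_j$.

For the bounds in (C3), let $\alpha\propto N(\mu_0,\Sigma_0)$. Then $\mathrm{Cov}\,\theta_j=(n_j\sigma^{-2}I+\Sigma_0^{-1})^{-1}$ and $E\theta_j-\bar X_j=(\mathrm{Cov}\,\theta_j)\Sigma_0^{-1}(\mu_0-\bar X_j)$.

**The coupling in Theorem 1** uses the weights $W$ of (C2) to define $\mathbb B_n$.

**Lemma 5.** *There is $\Lambda=\ell^C\ge\ell$ such that whp:*

*(i) $\min_ip(X_i)\ge e^{-\Lambda}$.*

*(ii) For each fixed $k$, $\int|z-x|^kF^x(dz)\lessapprox\sigma^k$ uniformly on $\Omega=\{x:p(x)\ge e^{-\Lambda-2}\}$. Also $\max_i|Z_i-X_i|\lessapprox\sigma$.*

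*(iii) $V\lessapprox1/n$ and $P(\langle x\rangle^m1_{|x|>2L})\lessapprox1/n$.*

*(iv) $M\lessapprox\sigma^{-d}$.*

*Proof.* Condition on $\sigma$ in the range of Lemma 4.

(i) By Bayes' formula, $E[1/p(X_i)\mid X,\sigma]$ is the reciprocal of the predictive density of $X_i$ given $\sigma$ and the other observations. By the Pólya urn formula, this density is at least $(\phi_\sigma*\alpha)(X_i)/(|\alpha|+n)\ge e^{-\ell^C}$. Apply Markov's inequality and a union bound.

(ii) For $x\in\Omega$,
$$\int e^{|z-x|^2/(2\sigma^2)}F^x(dz)=\frac{(2\pi\sigma^2)^{-d/2}}{p(x)}\le e^{\ell^C}.$$
Hence $F^x(|z-x|>t\sigma)\le e^{\ell^C-t^2/2}$. Both claims follow, the second by (i) and (C1).

(iii) Use (C2). We have $EV\le|\alpha|/n$ and $E\int\langle x\rangle^mp_{F',\sigma}\lesssim1$. The other components are centred in $B_{L+1}$ by (ii), and contribute $O(e^{-cL^2})$.

(iv) This is trivial if $\sigma<1/n$. Otherwise, by Lemma 2, the conditional posterior of the stick-breaking variables has density at most $\exp(\ell^C\sigma^{-d})$ with respect to their prior. Apply (F2) with $\varepsilon=e^{-\Lambda}n^{-d-2}$ and $H=\lceil\ell^{C'}\sigma^{-d}\rceil$, with $C'$ large. It shows that whp $\sum_{h>H}\pi_h\le\varepsilon$. By (C1) and (i), each $Z_i$ then misses the first $H$ atoms with probability at most $\varepsilon\sigma^{-d}e^\Lambda\le n^{-2}$. ∎

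The next lemma is needed only for $d\ge4$, for Corollary (c) and for Theorem 2. Write $d_H$ for the Hellinger distance.

**Lemma 6.** *Let $P_0$ satisfy (T) and have a bounded positive density $f_0$. Let $\epsilon_n=n^{-\nu}$ with $0<\nu<1/2$. Suppose that, along a sequence of $n$, there are $w_n\le1$ and $q_n\in\mathcal M_{w_n}$ with*
$$w_n^{-d_*}\le n\epsilon_n^2,\qquad\sup_{B_L}|q_n/f_0-1|\lessapprox\epsilon_n,\qquad\int_{B_L^c}q_n\le1/n.$$
*Then, along that sequence, whp $d_H(p,f_0)\lessapprox\epsilon_n$ and $\sigma^{-d_*}\lessapprox n\epsilon_n^2$. Under (S$_\beta$) the hypothesis holds for all large $n$, with $\nu=\beta/(2\beta+d_*)$.*

*Proof.* The function $y=(q_n/f_0-1)1_{B_L}$ satisfies $|P_0y|\le1/n$ and $\|y\|_\infty\lessapprox\epsilon_n$. Chebyshev's inequality, $\log(1+y)\ge y-y^2$ and (2) give, whp,
$$m_n\ge\exp(-\ell^Cn\epsilon_n^2)\prod_if_0(X_i).$$
Put $H=\lceil\ell^{C+1}n\epsilon_n^2\rceil$. Following [STG], take the sieve
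$$\sum_{h>H}\pi_h\le1/n,\qquad\max_{h\le H}|z_h|\le n,\qquad H^{-1/\kappa}\le\sigma\le e^H.$$
By (F2) and the Gaussian and gamma tails, its complement has prior mass at most $e^{-cH}$. Discretising $H$ weights, $H$ locations and $\log\sigma$ gives an $L^1$-net of radius $C/n$ and log-cardinality $O(H\ell)$.

The standard testing argument [GGV, proof of Theorem 2.1] now shows that whp the draw lies in the sieve and $d_H(p,f_0)\lesssim(H\ell/n)^{1/2}\lessapprox\epsilon_n$. In particular $\sigma^{-\kappa}\le H$. Moreover, $P$ gives mass at least $1/2$ to a union of $H$ balls of radius $C\sigma$, so $P_0$ gives this union mass at least $1/4$. Since $f_0$ is bounded, $\sigma^{-d}\lesssim H$.

Now assume (S$_\beta$), and put $w=w_n=n^{-1/(2\beta+d_*)}$. Let $x\in B_{2L}$. Then $f_0(x)\ge e^{-\ell^C}$, and $f_0/f_0(x)$ has $C^\beta$-norm $\lessapprox1$ on the ball of radius $\sqrt w$ about $x$. Our kernels have mass $O(e^{-c/w})$ outside that ball. Taylor's formula therefore gives, uniformly on $B_{2L}$,
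$$T_wf_0=(1+o(1))f_0,\qquad|S_wf_0/f_0-1|\lessapprox w^\beta=\epsilon_n.$$
So $\tilde q=K_w(1_{B_{2L}}T_wf_0)$ is a positive mixture, with $|\tilde q/f_0-1|\lessapprox\epsilon_n$ on $B_L$. Also $\int_{B_L^c}\tilde q\le2\int_{B_L^c}K_wf_0\le n^{-2}$. Normalising $\tilde q$ gives $q_n$. ∎

**The capped prior.** Statements conditional on $\sigma$ are unchanged. Inequalities (2) and (3) hold for $w\le s_n$, which suffices for Proposition 3. The upper bound in Lemma 4, the only use of (R), is automatic. For its lower bound use $\phi_1\in\mathcal M_{s_n}$. In Lemma 6 replace $w_n$ by $\min(w_n,s_n)$. Upper bounds on prior mass increase by a factor $\exp(n^{o(1)})$, which affects neither proof.

## 5. The theorem for score functions

Decreasing $\gamma$ if necessary, we may assume that it is not an integer, that $\gamma<2$ if $d\le3$, and that $\gamma<\beta+2$ if $d\ge4$. Fix $\eta>0$ so small that
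$$(1-\eta)\gamma>d_*/2,\qquad\text{and, if }d\ge4,\quad\eta d<\beta+2-d/2.\tag{8}$$
For $d\ge4$ we have $d_*=d$, and Lemma 6 gives whp
$$d_H(p,f_0)\lessapprox\sigma^\beta,\qquad n^{-1/2}\lessapprox\sigma^{\beta+d/2}.\tag{9}$$

Let $\mathcal G_n$ be the set of $g$ supported in $B_{3L}$ with $\|g\|_{C^\gamma}\le1$. Call a quantity *negligible* if, for some $c>0$, whp its absolute value is $\lessapprox\sigma^c$ uniformly over $g\in\mathcal G_n$. By Lemma 4, negative powers of $n$ are negligible. The same lemma shows that a negligible quantity times any power of $\ell$ tends to zero in probability.

From now on $w=\sigma^{1-\eta}$ and $\tilde g=S_wg$. Define
$$a_g(x,z)=\tilde g(z)+\nabla\tilde g(z)\cdot(x-z),\qquad Ag(x)=\int a_g(x,z)F^x(dz).$$
Up to centring, $Ag$ is the score for reweighting and moving the atoms of $F$. Note that $P(Ag)=F\tilde g$.

**Proposition 7.** *$\Delta(Ag)-\Delta^Bg$ is negligible, and whp $\sup_{\mathcal G_n}|\Delta^Bg|\lessapprox1$.*

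*Proof.* Fix $t\in(d/2,\gamma)$. Elements of $\mathcal G_n$ have Sobolev norm $\|g\|_{H^t}\lesssim L^{d/2}$. For any finite signed measure $\mu$, Fourier inversion and Cauchy–Schwarz give
$$\sup_{\mathcal G_n}|\mu g|^2\lessapprox\int|\mu e_\xi|^2\langle\xi\rangle^{-2t}d\xi.\tag{10}$$
For fixed numbers $y_i$, the Dirichlet covariance formula gives
$$nE\Big|\sum_i(W_i-1/n)y_i\Big|^2\le\max_i|y_i|^2.\tag{11}$$
Together with Markov's inequality, these prove the second claim.

Put $b(\xi)=\min(1,w|\xi|)$, so that $\int b^2\langle\xi\rangle^{-2t}d\xi\lesssim w^c$ for some $c>0$. By (10), a random signed measure $\mu$ is negligible on $\mathcal G_n$ provided that whp
$$E|\mu e_\xi|^2\lessapprox b(\xi)^2\quad\text{for all }\xi,\tag{12}$$
where the expectation is conditional on variables that include $\sigma$.

For $g=e_\xi$ we have $\tilde g=\{1-(1-e^{-w^2|\xi|^2/2})^r\}e_\xi$. Hence
$$\|\tilde g-g\|_\infty+\sigma\|\nabla\tilde g\|_\infty\lesssim b(\xi).\tag{13}$$

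Now write $\Delta(Ag)-\Delta^Bg=E_1+E_2+E_3+E_4$, where
$$\begin{aligned}
E_1&=\sqrt n\Big\{F\tilde g-\sum_iW_i\tilde g(Z_i)\Big\},\\
E_2&=\sqrt n\sum_i(W_i-1/n)\{\tilde g(Z_i)-g(X_i)\},\\
E_3&=n^{-1/2}\sum_i\{a_g(X_i,Z_i)-Ag(X_i)\},\\
E_4&=n^{-1/2}\sum_i\nabla\tilde g(Z_i)\cdot(Z_i-X_i).
\end{aligned}$$
Each term is a finite signed measure applied to $g$.

*The term $E_1$.* By (C2) and Lemma 5(iii), $|E_1|\le2\sqrt nV\|\tilde g\|_\infty\lessapprox n^{-1/2}$.

*The term $E_2$.* Condition on $(X,Z,\sigma)$. Then (11), (13) and Lemma 5(ii) give (12).

*The term $E_3$.* Condition on $(X,F,\sigma)$. The summands are independent and centred by (C1). Also $|a_g(x,z)-\tilde g(x)|\le2\|\nabla\tilde g\|_\infty|x-z|$. So (13) and Lemma 5(i)–(ii) give (12).

*The term $E_4$.* Condition as in (C3), and write
$$E_4=n^{-1/2}\sum_{j\le M}Y_j,\qquad Y_j=n_j\nabla\tilde g(\theta_j)\cdot(\theta_j-\bar X_j).$$
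The $Y_j$ are independent, and $E|Y_j|^2\lessapprox n_j\sigma^2\|\nabla\tilde g\|_\infty^2$. By (13), $E_4$ minus its conditional mean satisfies (12).

For the mean, let $g\in\mathcal G_n$. Gaussian integration by parts, (C3) and (1) give
$$|EY_j|\lessapprox\sigma^2\|\tilde g\|_{C^2}\lesssim\sigma^{\min(\gamma,2)}.$$
So the conditional mean of $E_4$ is $\lessapprox M\sigma^{\min(\gamma,2)}/\sqrt n$ in absolute value. If $d\le3$, then $M/\sqrt n\le\sqrt M\lessapprox\sigma^{-d/2}$, which gives the bound $\sigma^{\gamma-d/2}$. If $d\ge4$, Lemma 5(iv) and (9) give the bound $\sigma^{\beta+2-d/2}$. Both are negligible. ∎

## 6. The remainder, and proof of Theorem 1

Let $N=\sup_{\mathcal G_n}|\Delta g|$. It is finite, since $N\le2\sqrt n$.

**Proposition 8.** *$\Delta(g-Ag)/(1+N)$ is negligible.*

*Proof.* The argument is deterministic on the events already constructed, and uniform over $g\in\mathcal G_n$. By (1) and (6),
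$$|\Delta(g-\tilde g)|\lessapprox\sigma^{-d_*/2}w^\gamma,$$
which is negligible by (8). It remains to treat
$$R(x)=\tilde g(x)-Ag(x)=\int\rho(x,z)F^x(dz),\qquad\rho(x,z)=\tilde g(x)-a_g(x,z).$$

**Step 1: localisation.** Differentiating under the integral and using Lemma 5(ii) gives $\sigma^{|k|}|D^kp|/p\lessapprox1$ on $\Omega$, for each fixed multi-index $k$. Also $-\Lambda-2\le\log p\le d\log(1/\sigma)$ there. Hence, including the case $k=0$,
$$\sigma^{|k|}|D^k\log p|\lessapprox1\quad\text{on }\Omega.\tag{14}$$

Let $\chi=\chi_1(\cdot/L)$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $B_{2L}$ and supported in $B_{3L}$. Let $\vartheta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Put
$$\psi=\chi\cdot\vartheta(\Lambda+\log p).$$
By (14) and Lemma 5, for each fixed $s$,
$$\|\psi\|_{s,\sigma}\lessapprox1,\qquad\psi(X_i)=1,\qquad P(1-\psi)\le P(B_{2L}^c)+CL^de^{-\Lambda}\lessapprox1/n.\tag{15}$$

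We have $|\rho|\lesssim1+|x-z|/\sigma$. Under $p(x)\,dx\,F^x(dz)$, the vector $(x-z)/\sigma$ is standard normal. So $PR^4\lesssim1$ by Jensen's inequality. Hölder's inequality and (15) give $|\Delta((1-\psi)R)|\lessapprox n^{-1/4}$. It therefore suffices to bound $\Delta(\psi R)$.

**Step 2: Taylor expansion.** Let $J=\max(1,\lfloor\gamma\rfloor)$ and $\varphi(t)=\tilde g(x+t(z-x))$. Then $\rho=\int_0^1t\varphi''(t)\,dt$. Expanding $\varphi''$ gives
$$\rho(x,z)=\sum_{2\le|k|\le J}u_k(x)\Big(\frac{z-x}\sigma\Big)^k+\rho'(x,z),\qquad u_k=\frac{|k|-1}{k!}\sigma^{|k|}D^k\tilde g.\tag{16}$$
Here $\rho'$ is the integral of $\varphi^{(J+1)}$ over $[0,1]$ against a fixed polynomial.

By (1), $\sigma^{|k|}\|D^k\tilde g\|_\infty\lesssim\sigma^\gamma$ for $|k|\ge J+1$. Hence, for every fixed $k$,
$$\sigma^{|k|}|D_x^k\rho'(x,z)|\lesssim\sigma^\gamma(1+|x-z|/\sigma)^{J+1}.$$
Let $R'(x)=p(x)^{-1}\int\rho'(x,z)\phi_\sigma(x-z)F(dz)$. Leibniz's rule, Lemma 5(ii), (14) and (15) give $\|\psi R'\|_{s,\sigma}\lessapprox\sigma^\gamma$ for each fixed $s$. By (6),
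$$|\Delta(\psi R')|\lessapprox\sigma^{\gamma-d_*/2}.$$
If $d\le3$, the sum in (16) is empty and the proof is complete. From now on $d\ge4$.

**Step 3: splitting the remaining terms.** Completing the square gives
$$\int e^{t\cdot(z-x)/\sigma}F^x(dz)=e^{|t|^2/2}\,p(x+\sigma t)/p(x).$$
Differentiate at $t=0$. This shows that $\int\{(z-x)/\sigma\}^kF^x(dz)=\mu_k[\log p](x)$, where $\mu_k[f]$ is a universal polynomial in the functions $\sigma^{|j|}D^jf$, $1\le|j|\le|k|$.

Let $\lambda=S_\sigma\{\chi(\cdot/3)\log f_0\}$. By (S$_\beta$) and (1),
$$\sup_{B_{6L}}|\lambda-\log f_0|\lessapprox\sigma^\beta,\qquad\|\lambda\|_{C^t}\lessapprox1+\sigma^{\beta-t}.\tag{17}$$
The part of $\psi R$ still to be bounded is $h_1+h_2$, where
$$h_1=\chi\sum_ku_k\mu_k[\lambda],\qquad h_2=\psi\sum_ku_k\big(\mu_k[\log p]-\mu_k[\lambda]\big)+(\psi-\chi)\sum_ku_k\mu_k[\lambda].$$
The sums run over $2\le|k|\le J$. For each fixed $s$, (1) gives
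$$\|u_k\|_{s,\sigma}\lesssim\sigma^2,\qquad\|u_k\|_{C^\gamma}\lesssim(\sigma/w)^{|k|}\le\sigma^{2\eta}.\tag{18}$$

**Step 4: $h_1$ is small in $C^\gamma$.** Recall the product inequality
$$\|fh\|_{C^\gamma}\lesssim\|f\|_\infty\|h\|_{C^\gamma}+\|f\|_{C^\gamma}\|h\|_\infty.$$
With (17), it gives $\|\mu_k[\lambda]\|_\infty\lessapprox1$ and $\|\mu_k[\lambda]\|_{C^\gamma}\lessapprox1+\sigma^{\beta-\gamma}$. Since $h_1$ is supported in $B_{3L}$, (18) yields
$$|\Delta h_1|\le N\|h_1\|_{C^\gamma}\lessapprox N(\sigma^{2\eta}+\sigma^{\beta+2-\gamma}).$$
Both exponents are positive.

**Step 5: $h_2$ is small in $L^2(P)$.** Fix an integer $s>\max(d,J,\beta J/\eta)$. This choice does not depend on $r$, so we may assume $r\ge s$. Put $v=\log p-\lambda$.

Tile $\mathbb R^d$ by cubes of side $\sigma\ell^{-C}$, and let $U$ be the union of the cubes $Q$ that meet the support of $\psi$. On that support $\log p\ge-\Lambda-1$. So, for large $C$, (14) and continuity show that each such cube lies in $\Omega\cap B_{6L}$, and that $\log p$ oscillates by at most $1$ on it.

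On $U$ we have $\sigma^{|j|}|D^jv|\lessapprox1$ for $0\le|j|\le s$. In particular $v^2\lessapprox(1-e^{-v/2})^2$ there. By (9) and (17),
$$\int_Up\,v^2\lessapprox\int_{B_{6L}}(\sqrt p-e^{\lambda/2})^2\lessapprox\sigma^{2\beta}.$$

On the unit cube, Sobolev interpolation gives $\|D^jf\|_{L^2}\lesssim\|f\|_{L^2}^{1-|j|/s}\|f\|_{H^s}^{|j|/s}$. Rescaling to $Q$, we get
$$\frac1{|Q|}\int_Q|\sigma^{|j|}D^jv|^2\lessapprox\Big(\frac1{|Q|}\int_Qv^2\Big)^{1-|j|/s}.$$
Multiply by $P(Q)$, sum over the cubes, and use Jensen's inequality. Since $p$ varies by a factor of at most $e$ on each cube, for $|j|\le J$ we obtain
$$\int_Up\,|\sigma^{|j|}D^jv|^2\lessapprox\sigma^{2\beta(1-|j|/s)}\le\sigma^{2\beta-2\eta}.$$

The arguments of the polynomials $\mu_k$ are $\lessapprox1$ on $U$. Therefore (18), (15) and (9) give
$$\|h_2\|_{L^2(P)}\lessapprox\sigma^2(\sigma^{\beta-\eta}+n^{-1/2})\lessapprox\sigma^{\beta+2-\eta}.$$
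Also $\|h_2\|_{s,\sigma}\lessapprox\sigma^2$, by (14), (15), (17) and (18). Apply (7) at scale $\sigma^{1+\eta}$, and use (9):
$$|\Delta h_2|\lessapprox\sigma^{-(1+\eta)d/2}\big\{\sigma^{\beta+2-\eta}+\sigma^{\beta+2-\eta d/2}+\sigma^{2+\eta s}\big\}\lesssim\sigma^{\beta+2-d/2-\eta d}.$$
This is negligible by (8). ∎

**Proof of Theorem 1.** Propositions 7 and 8 give, whp,
$$\sup_{\mathcal G_n}|\Delta g-\Delta^Bg|\le\ell^C\sigma^c(1+N),\qquad N\le\ell^C+\ell^C\sigma^c(1+N).$$
By Lemma 4, $\ell^C\sigma^c\le1/2$ whp. Hence $N\lessapprox1$, and $\sup_{\mathcal G_n}|\Delta g-\Delta^Bg|$ is negligible.

For $g\in\mathcal G$ we have $\|\chi g\|_{C^\gamma}\lessapprox1$. The function $(1-\chi)g$ vanishes at the data, and $P|(1-\chi)g|\lessapprox1/n$ by Lemma 5(iii). This proves the coupling statement.

A class of functions with $C^\gamma$-norms at most $M_j$ on unit cubes $I_j$ tiling $\mathbb R^d$ is $P_0$-Donsker if $\gamma>d/2$ and $\sum_jM_jP_0(I_j)^{1/2}<\infty$ [VW, Example 2.10.25]. By (T), this applies to $\mathcal G$. For a Donsker class with a square-integrable envelope, $\Delta^B$ converges conditionally, in probability, to the $P_0$-Brownian bridge [PW]. The coupling transfers this convergence to $\Delta$. ∎

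**Proof of the Corollary.** Part (a) follows from convergence of the posterior quantiles and the central limit theorem.

For (b), note that $d_*/2<1$, and that the 1-Lipschitz functions vanishing at $0$ form a bounded subset of $C^1_1$. Apply Theorem 1, the Donsker property and Kantorovich duality.

For (c), the inequality $\cosh\ge1$ gives
$$p(x+y)+p(x-y)\ge2p(x)e^{-|y|^2/(2\sigma^2)}.$$
Let $B$ be the ball of radius $\sigma$ about $x$. Then
$$\sigma^dp(x)\lesssim P(B)\le2P_0(B)+2d_H^2(p,f_0).$$
Since $\beta>d_*/2$, the rate in Lemma 6 satisfies $n\epsilon_n^4\le n^{-c}$. Thus $\sigma^{-d}d_H^2(p,f_0)\lessapprox n^{-c}$, and whp $\|p\|_\infty\lesssim1$. It follows that $\|p-f_0\|_2^2\lesssim d_H^2(p,f_0)=o(n^{-1/2})$ whp. Finally,
$$\int p^2-\int f_0^2=2(P-P_0)f_0+\|p-f_0\|_2^2.$$
By (S$_\beta$), $f_0\in C^\beta_m$ for some $m$. Apply Theorem 1 to $g=2f_0$. ∎

## 7. Proof of Theorem 2

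As in [RR, CR], we use a density with gaps in its spectrum. We may assume $\beta>d$. Choose $b>\beta$ and $\gamma<\gamma'<a/2<d_*/2$. Put $t_j=2^{j!}$ and
$$u=\sum_{j\ge3}t_j^{-b}\cos(t_jx_1),\qquad f_0=c_0\phi_1(1+u),\qquad g=\sum_{j\ge3}t_j^{-\gamma'}\cos(t_jx_1),$$
where $c_0$ is the normalising constant. Since $\sum_jt_j^{-b}\le1/4$, we have $c_0\ge4/5$.

Clearly $g\in C^\gamma$, and (T) and (S$_\beta$) hold. The Fourier transform of $\phi_1$ is positive, so
$$P_0\cos(t_jx_1)\ge t_j^{-b}/4.\tag{19}$$
For $t_{j-1}<t\le t_j$, the supremum in (R) is therefore at least $t^{-(b+1)j}/4$. Since $j\le\log t$ for large $t$, condition (R) holds.

Take $n=\lceil t_j^{2b+a}\rceil$ and $\epsilon_n=n^{-b/(2b+a)}$. Then
$$\epsilon_n\asymp t_j^{-b},\qquad n\epsilon_n^2\asymp t_j^a,\qquad t_{j-1}=n^{o(1)}.$$
Let the subscripts $<j$ and $\ge j$ denote partial sums, and let $q_n\propto\phi_1(1+u_{<j})$. With $v=1/t_{j-1}$,
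$$1+u_{<j}=K_v\Big\{1+\sum_{3\le i<j}t_i^{-b}e^{v^2t_i^2/2}\cos(t_ix_1)\Big\}.$$
The function in braces is positive, so $q_n\in\mathcal M_{v/\sqrt2}$ by Lemma 1. Also $|q_n/f_0-1|\lesssim\epsilon_n$, and $q_n$ has Gaussian tails.

Lemma 6 now gives $\sigma^{-1}\lessapprox t_j^{a/d_*}$ whp. Since $a<d_*$, we get $\sigma t_j\ge n^c$ for some $c>0$. Hence
$$|Pg_{\ge j}|\lesssim e^{-\sigma^2t_j^2/2}=o(n^{-1}),$$
whereas (19) gives
$$\sqrt n\,P_0g_{\ge j}\ge t_j^{a/2-\gamma'}/4\ge n^{2\delta}$$
for some $\delta>0$ and all large $j$.

Finally, $\|g_{<j}\|_{C^{d+1}}=n^{o(1)}$. Theorem 1 and the Donsker property of the unit ball of $C^{d+1}$ give $\sqrt n|(P-P_0)g_{<j}|\le n^{o(1)}$ whp. Therefore $\sqrt n|Pg-P_0g|>n^\delta$ whp along this subsequence. ∎
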